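\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\hQ}{\widehat{Q}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}
\title[Collapse of the magnetic field]{Self-similar collapse of the magnetic field with bounded density for the 3-D compressible magnetohydrodynamic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe a finite time singularity of the 3-D viscous compressible isentropic MHD equations without resistivity, for every adiabatic exponent $\gamma>1$ and all physical viscosities. The initial magnetic field is smooth, compactly supported and azimuthal. The initial density may be positive everywhere except on a line segment, and the energy may be arbitrarily small. Density and velocity remain bounded up to the blow-up time $T$, while the magnetic field grows like $(T-t)^{-1/2}$ in a filament of radius $(T-t)^{1+\sqrt3/2}$. After rescaling, the field converges to an explicit profile which depends neither on the data nor on the parameters of the fluid. Consequently the density criterion, the Serrin type criterion and the small energy global existence theorem, known for Navier--Stokes or resistive flows, all fail at zero resistivity.
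\end{abstract}

\keywords{MHD, zero resistivity, vacuum, self-similar blow-up, Z-pinch, blow-up criterion.}

\maketitle

\section{Introduction}

A current flowing along a column of conducting gas creates an azimuthal magnetic field, and the tension of this field squeezes the column. This is the pinch effect. We show that in a viscous, perfectly conducting gas it can concentrate the field on the axis in finite time. The motion of such a gas in $\R^3$, assumed isentropic, is governed by
\begin{equation}\label{mhd}
\begin{cases}
H_t-\rot(u\times H)=0,\qquad \dv H=0,\\[3pt]
\rho_t+\dv(\rho u)=0,\\[3pt]
(\rho u)_t+\dv(\rho u\otimes u)+\nabla P+Lu=\rot H\times H.
\end{cases}
\end{equation}
The unknowns are the magnetic field $H$, the density $\rho$ and the velocity $u$. The pressure and the Lam\'e operator are
\[
P=A\rho^\gamma,\qquad Lu=-\mu\triangle u-(\lambda+\mu)\nabla\dv u,
\]
and we assume only that
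\begin{equation}\label{phys}
A>0,\qquad \gamma>1,\qquad \mu>0,\qquad \lambda+\tfrac23\mu\ge0 .
\end{equation}
We put $\nu=2\mu+\lambda$ and study the Cauchy problem
\begin{equation}\label{ic}
(H,\rho,u)|_{t=0}=(H_0,\rho_0,u_0),\qquad (H,\rho,u)\to(0,\overline\rho,0)\quad\text{as }|x|\to\infty,
\end{equation}
where $\overline\rho\geq0$ is a constant.

We write $|f|_p$ for the norm of $L^p(\R^3)$ and $[f]_\alpha$ for the H\"older seminorm. Further, $D^{k,p}=\{f:\nabla^kf\in L^p\}$, $D^k=D^{k,2}$ and $D_0^1=D^1\cap L^6$. Cylindrical coordinates are denoted by $(r,\theta,z)$. We call $(H,\rho,u)$ a \emph{strong solution} on $[0,T)$ if, on every compact subinterval,
\begin{equation}\label{strong}
\begin{split}
&(H,\rho-\overline\rho)\in C_t(H^1\cap W^{1,6}),\qquad u\in C_t(D_0^1\cap D^2)\cap L^2_tD^{2,6},\\
&u_t\in L^2_tD_0^1,\qquad \sqrt\rho\,u_t\in L^\infty_tL^2 .
\end{split}
\end{equation}
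For the local existence and uniqueness of strong solutions with vacuum we refer to \cite{CCK,FY,XiZhu}. Zhu \cite{Zhu} obtained classical solutions.

\begin{theorem}[\cite{Zhu}]\label{local}
Let $3<q\le6$, $\rho_0\ge0$, $(H_0,\rho_0-\overline\rho,P_0-A\overline\rho^\gamma)\in H^2\cap W^{2,q}$, $\dv H_0=0$ and $u_0\in D_0^1\cap D^2$. Suppose that
\[
Lu_0+\nabla P_0-\rot H_0\times H_0=\sqrt{\rho_0}\,g_1\quad\text{for some }g_1\in L^2.
\]
Then \eqref{mhd}--\eqref{ic} has a unique local solution which keeps this regularity and is classical for $t>0$.
\end{theorem}

Zhu asked which singularities these solutions can form, and by what mechanism. Most of what is known consists of necessary conditions for a breakdown at time $T$. Improving on Xu--Zhang \cite{XuZhang}, he proved in bounded domains that the deformation tensor $D(u)=\frac12(\nabla u+\nabla u^\top)$ must satisfy
\begin{equation}\label{crit}
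\int_0^T|D(u)|_\infty\dd t=\infty .
\end{equation}
When $H=0$ and $\lambda<7\mu$, Sun--Wang--Zhang \cite{SWZ} showed that the density itself must become unbounded. With positive resistivity, Huang--Li \cite{HL} showed that a bound on the density and a Serrin condition on the velocity exclude blow-up, with no hypothesis on $H$. It is pointed out in \cite{Zhu} that the method there gives no criterion in terms of $|\rho|_\infty$ for \eqref{mhd}. The later criterion of Xi--Zhu \cite{XiZhu} requires bounds on both $\rho$ and $H$.

Examples of breakdown are of two kinds. The implosions of Merle--Rapha\"el--Rodnianski--Szeftel \cite{MRRS} (see also \cite{CGSS}) solve \eqref{mhd} with $H=0$ for a restricted range of $\gamma$. Their density and velocity are unbounded. For $H\ne0$, Huang--Xin--Yan \cite{HXY} proved that radial solutions in a two-dimensional disc have a finite life span if a central vacuum disc carries a nonzero magnetic flux. Gu--Huang \cite{GH} extended this to flows with entropy, and to $z$-independent flows in a periodic cylinder. These proofs derive a contradiction from the energy inequality and do not describe the singularity. The earlier nonexistence theorem of Rozanova \cite{Ro} concerns a class in which local existence is not known; see \cite{HXY}.

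It is thus natural to ask whether the magnetic field alone can blow up in a three-dimensional flow of finite energy, and what such a singularity looks like. To answer this, fix smooth axisymmetric functions $\omega$ and $\varrho$ on $\R^3$ with the following properties.
\begin{itemize}
\item[(A1)] $\omega\not\equiv0$ is supported in $\{r<1,\ |z|<1\}$, and $\omega(\cdot,z)\equiv0$ whenever $\omega(0,z)=0$.
\item[(A2)] $\varrho\ge0$ is constant outside a compact set. In the slab $|z|\le3$ it depends only on $r$, and $\varrho\le Cr^4$ there.
\end{itemize}
For instance, products $\omega=\omega_1(r)\omega_2(z)\not\equiv0$ with this support and $\omega_1(0)\ne0$ satisfy (A1); no sign or monotonicity is needed. Given positive numbers $\eps,l,H_*,\rho_*$, put $x^\eps=(x_1,x_2,\eps x_3)$ and
\begin{equation}\label{data}
H_0=H_*\,\omega\Big(\frac{x^\eps}{l}\Big)\frac rl\,e_\theta,\qquad
\rho_0=\rho_*\,\varrho\Big(\frac{x^\eps}{l}\Big),\qquad
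u_0=L^{-1}(\rot H_0\times H_0-\nabla P_0).
\end{equation}
Since $|\nabla\varrho|^2\le C\varrho$, these data satisfy the hypotheses of Theorem \ref{local}, with $g_1=0$.

Let $\beta=1+\frac{\sqrt3}2$. We define a positive function $\cB$ on $(0,\infty)$ parametrically by
\begin{equation}\label{profile}
y=\frac{\xi^{1/2}}{(1-\xi)^{\beta}(1+\xi)^{2-\beta}},\qquad
\cB(y)^2=(3+\sqrt3)\,\frac{\xi(1-\xi^2)}{(1+\sqrt3\,\xi)^2},\qquad 0<\xi<1 .
\end{equation}

\begin{theorem}[\textbf{Collapse of the magnetic field}]\label{main}
Assume \eqref{phys}, {\rm(A1)} and {\rm(A2)}. For every sufficiently small $\eps>0$ there is $\delta>0$ with the following property. If
\begin{equation}\label{small}
\delta_1:=\frac{\rho_*l^2H_*^2}{\nu^2}\le\delta,\qquad \delta_2:=\frac{A\rho_*^\gamma}{H_*^2}\le\delta,
\end{equation}
then the strong solution with data \eqref{data} has a finite maximal time of existence $T$, and the following statements hold.
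\begin{enumerate}
\item[(i)] The density and the velocity stay bounded:
\[
\sup_{0\le t<T}\big(|\rho(t)|_\infty+|u(t)|_\infty+|\nabla u(t)|_2\big)<\infty .
\]
\item[(ii)] For some constant $C$ and some $e\in L^2(0,T)$,
\[
\frac{C^{-1}}{\sqrt{T-t}}\le|H(t)|_\infty\le\frac{C}{\sqrt{T-t}},\qquad
|H(t,x)|\le\frac{C}{r^{2-\sqrt3}},\qquad
|\nabla u(t)|_\infty\le\frac C{T-t}+e(t).
\]
\item[(iii)] The current $\rot H$ is unbounded along at least one particle trajectory $(0,0,z(t))$ on the axis. For every such trajectory there are a sign and a number $\ell_0>0$ such that
\begin{equation}\label{asym}
H(t,r,z(t))=\pm\sqrt{\frac{\nu}{T-t}}\;\cB\Big(\frac{r}{\ell_0(T-t)^{\beta}}\Big)\Big(1+O\big(r^\kappa+(T-t)^\kappa\big)\Big)e_\theta
\end{equation}
as $(r,t)\to(0,T)$. Here $\kappa>0$ depends only on $\mu$ and $\lambda$.
\end{enumerate}
\end{theorem}

In physical terms, the column is slender and has small Reynolds number $\delta_1$ and small ratio $\delta_2$ of gas pressure to magnetic pressure. The data are not assumed to be close to the profile.

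\begin{remark}[Blow-up criteria]\rm
By (i), no continuation criterion for \eqref{mhd}--\eqref{ic} can involve only $|\rho|_\infty$ and Serrin norms of $u$, whatever $\gamma,\mu,\lambda$ may be. So the theorems of \cite{SWZ,HL} have no non-resistive analogue with vacuum, and $H$ cannot be dropped from the criterion of \cite{XiZhu}. By (ii), $|\nabla u|_\infty$ belongs to weak $L^1(0,T)$. Hence the version of \eqref{crit} with weak $L^1$ in place of $L^1$ is false for the Cauchy problem.
\end{remark}

\begin{remark}[Small data]\rm
Let $0\le\phi\le1$ belong to $C_c^\infty(-1,1)$ and equal $1$ exactly on $[-\frac12,\frac12]$. Given $\overline\rho>0$, take $\rho_*=\overline\rho$ and $\varrho=1-(1-r^4)\phi(r)\phi(z/6)$. Then $0\le\rho_0\le\overline\rho$, and $\rho_0$ vanishes only on a segment. Fix $H_*$ large and let $l\to0$. Then \eqref{small} holds, and both the energy and the $H^1$ norm of $(H_0,\rho_0-\overline\rho,u_0)$ tend to zero. Thus the global existence theorem of Li--Xu--Zhang \cite{LXZ} fails without resistivity. For $\overline\rho=0$, take $\varrho=r^4\phi(r)\phi(z/6)$, $l=1$, $\rho_*=H_*^2$ and let $H_*\to0$. Then $(H_0,\rho_0)\to0$ in $C_c^\infty$ and $u_0\to0$ in $H^3$.
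\end{remark}

\begin{remark}[Scope]\rm
Our solutions are axisymmetric, with azimuthal field and no swirl. In this class $|H|/(r\rho)$ is transported, so (i) and (ii) are incompatible if $\inf\rho_0>0$. Some vacuum is therefore necessary. The proof uses (A1) only through the support of $\omega$, bounds on finitely many derivatives, a point where $\omega(0,z)\neq0$, and the implication \eqref{dich}. Hence the conclusion persists, with the same $\eps$ and $\delta$, under all small smooth axisymmetric perturbations of $\omega$ supported in the same cylinder. We make no claim about perturbations that break the symmetry.
\end{remark}

Let us explain the proof. Write $H=be_\theta$. If inertia, pressure and $z$-derivatives are neglected, then $2\nu u^r=-r\int_r^\infty b^2\dd s/s$. This is the balance used in the vacuum disc in \cite{HXY}, where the conservation of flux is also a key point. Related pressureless relaxation models are studied in \cite{BM,MM}. The reduction of a singular integral to a radial integral is reminiscent of Elgindi \cite{El}. We observe that the planar model has a pointwise conservation law, which determines the shape of $b$ at each time through a scalar ODE. An integrated form of this law survives errors in $\nabla u$ that are integrable in time. Such errors are to be expected, since the radial scale $(T-t)^\beta$ is much smaller than the axial scale. To bound them we propagate high regularity along one transported, nearly vertical vector field, in the spirit of Chemin \cite{Ch}. We treat the inertia by Hoff's estimate \cite{Hoff} for the material derivative.

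Section 2 contains the scaling, the properties of $\cB$ and some auxiliary lemmas. In Section 3 we analyse the collapse under a bootstrap assumption on the error. In Section 4 we recover this assumption for approximate solutions without vacuum. In Section 5 we pass to the limit and prove Theorem \ref{main}.

\section{Preliminary}

We measure $x,t,H,\rho,u$ in the units $l$, $\nu/H_*^2$, $H_*$, $\rho_*$, $lH_*^2/\nu$, and replace $(\mu,\lambda)$ by $(\mu,\lambda)/\nu$. From now on $2\mu+\lambda=1$, $H_0=r\omega(x^\eps)e_\theta$ and $\rho_0=\varrho(x^\eps)$. Put $D_t=\partial_t+u\cdot\nabla$, $\dot u=D_tu$ and $G=\nabla u=(\partial_ju_i)_{ij}$. The momentum equation becomes
\begin{equation}\label{mom}
\delta_1\rho\dot u=\dv\Sigma,\qquad \Sigma=\mathbb T(G)-PI+H\otimes H-\tfrac12|H|^2I,\qquad P=\delta_2\rho^\gamma,
\end{equation}
where $\mathbb T(G)=\mu(G+G^\top)+\lambda(\tr G)I$. We split the velocity accordingly:
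\begin{equation}\label{split}
u=u^H+u^P+u^I,\qquad Lu^H=\rot H\times H,\quad Lu^P=-\nabla P,\quad Lu^I=-\delta_1\rho\dot u .
\end{equation}
We shall use $\int\mathbb T(\nabla V):\nabla V\ge\mu|\nabla V|_2^2$, and the identity
\begin{equation}\label{piola}
(V\cdot\nabla+\dv V)\dv\Sigma=\dv\big(V\cdot\nabla\Sigma+\Sigma\dv V-\Sigma(\nabla V)^\top\big),
\end{equation}
which holds for any vector field $V$ and any matrix field $\Sigma$.

All solutions below are axisymmetric, with $u=u^re_r+u^ze_z$ and $H=be_\theta$. Set
\[
w=\frac br,\qquad B=b^2,\qquad Q(r,z)=\int_r^\infty B(s,z)\frac{\dd s}{s}.
\]
Let $J$ be the Jacobian of the flow, so that $D_tJ=J\dv u$. The induction equation says that $wJ$, like $\rho J$, is constant along trajectories. Subscripts $r,\theta,z$ on a matrix refer to the frame $(e_r,e_\theta,e_z)$. In this frame we define
\begin{equation}\label{G0}
G^0=\operatorname{diag}\Big(\frac{B-Q}2,\,-\frac Q2,\,0\Big),\qquad E(t)=\|G(t)-G^0(t)\|_{C^\alpha(\R^3)} .
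\end{equation}
Thus $G^0$ is the horizontal gradient of $-\frac12Qre_r$. The H\"older norm includes the supremum and is taken on Cartesian components. The exponent $\alpha\in(0,\frac1{100})$ depends only on $\mu,\lambda$; it is fixed in \eqref{alpha}. We have
\begin{equation}\label{traj}
\begin{split}
&D_t\log r=-\tfrac12Q+O(E),\qquad D_t\log J=\tfrac12B-Q+O(E),\\
&D_tb=-(G_{rr}+G_{zz})b=\tfrac12\big(Q-B+O(E)\big)b .
\end{split}
\end{equation}

We first record the properties of the profile. Put
\[
c_*=\frac{3+\sqrt3}2=\beta+\frac12,\qquad f(p)=p-\frac2{3p}-\frac{p^2}3 .
\]
Note that $c_*<\frac{12}5$ and $\frac1\beta=2(2-\sqrt3)<\frac59$. We write $X\simeq X'$ when $X/X'$ is bounded above and below by positive constants.

\begin{lemma}\label{lprof}
We have $\cB\simeq\min(y,y^{\sqrt3-2})$, $|y\cB'|\le C\cB$, and $\cB(y)/y$ has a positive limit at $0$. Moreover,
\begin{equation}\label{pr1}
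\mathcal Q(y):=\int_y^\infty\cB^2\frac{\dd y}y=c_*(1-\xi),\qquad \cB^2\le\frac{\mathcal Q}\beta,\qquad \int_0^\infty\cB^4\frac{\dd y}y=c_*^2-2c_* .
\end{equation}
The functions $\bar m=\int_0^y\cB$ and $\bar p=1+\sqrt3\,\xi$ satisfy
\begin{equation}\label{pr2}
\cB=\frac{2\bar m}{\bar py},\qquad \frac{\dd\log y}{\dd\log\bar m}=\frac{\bar p}2,\qquad \frac{\dd\bar p}{\dd\log\bar m}=f(\bar p).
\end{equation}
\end{lemma}

\begin{proof}
Differentiating \eqref{profile} gives $\dd\xi/\dd\log y=2\xi(1-\xi^2)/\bar p^2=\cB^2/c_*$. The first assertions and the formula for $\mathcal Q$ follow. The ratio $\cB^2/\mathcal Q=2\xi(1+\xi)/\bar p^2$ increases with $\xi$ and equals $1/\beta$ at $\xi=1$. The function $\frac12\bar py\cB$ is a multiple of $y\sqrt{\xi(1-\xi^2)}$, so its logarithmic derivative with respect to $\log y$ is $1+(1-3\xi^2)/\bar p^2=2/\bar p$. Hence it equals $\bar m$. Since $f(\bar p)=\sqrt3\,\xi(1-\xi^2)/\bar p$, we obtain \eqref{pr2}. Finally,
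\[
\int_0^\infty\cB^4\frac{\dd y}y=\frac{2c_*^2}3\int_1^{1+\sqrt3}\frac{f(p)}p\dd p=\frac{2c_*^2}3\Big(\sqrt3-\frac32\Big)=c_*^2-2c_*.\qedhere
\]
\end{proof}

The next lemma lists standard Calder\'on--Zygmund, Hardy and interpolation inequalities.

\begin{lemma}\label{lell}
For $1<p<\infty$ we have $|\nabla^2L^{-1}F|_p\le C|F|_p$. For $2<p<\infty$ and axisymmetric $F$,
\begin{equation}\label{hardy}
\Big|\int_r^\infty F(s,z)\frac{\dd s}s\Big|_p+\Big|\frac1r\int_0^rF(s,z)\dd s\Big|_p\le C_p|F|_p .
\end{equation}
With $s=(\alpha+\frac3p)/(\frac12+\frac3p)$,
\begin{equation}\label{holder}
\|F\|_{C^\alpha}\le C|F|_p^{1-s}\big(|F|_p+[F]_{1/2}\big)^s .
\end{equation}
\end{lemma}

We also need a Gagliardo--Nirenberg inequality along a vector field $Y$. We write $YF=Y\cdot\nabla F$.

\begin{lemma}\label{lint}
Let $Y\in C_c^\infty(\R^3)$, $N\ge3$ and $|\dv Y|_{2N}\le3\Lambda$. Let $j\in\{0,1\}$, let $F$ be smooth, and put $x_k=\Lambda^{-k}|Y^{k-j}F|_{2N/k}$ for $j\le k\le N$. If $x_j\le\bar x$, then
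\[
x_k\le C_N\,\bar x^{\,1-s}(\bar x+x_N)^s,\qquad s=\frac{k-j}{N-j}.
\]
\end{lemma}

\begin{proof}
Let $j<k<N$, $p=2N/k$ and $\phi=Y^{k-j-1}F$. An integration by parts gives
\[
\int|Y\phi|^p\le C\int|\phi|\,|Y\phi|^{p-2}\big(|Y^2\phi|+|\dv Y||Y\phi|\big).
\]
By H\"older's inequality, $x_k^2\le Cx_{k-1}(x_{k+1}+x_k)$. Hence $\hat x_k=\max(\bar x,x_{j+1},\dots,x_k)$ satisfies $\hat x_k^2\le C\hat x_{k-1}\hat x_{k+1}$. So $\log\hat x_k+Ck^2$ is convex in $k$, which proves the claim.
\end{proof}

If $Y$ is axisymmetric without swirl, the cylindrical frame is constant along $Y$. The lemma then also applies to frame components of smooth matrix fields: one integrates over $r>r_0$ and lets $r_0\to0$.

\begin{lemma}\label{lsmooth}
Data with $(H_0,\rho_0-\overline\rho,u_0)\in H^\infty$ and $\inf\rho_0>0$ generate a unique local $H^\infty$ solution. It extends beyond a finite time $T'$ if, on $[0,T')$, the functions $\rho,\rho^{-1},u,H$ are bounded, $\nabla(\rho,H)\in L^\infty_tL^6$ and $\nabla u\in L^2_tW^{1,6}$.
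\end{lemma}

\begin{proof}
Local existence is classical \cite{Ka}. Let $k\ge3$ and $y_k=\|(H,\rho-\overline\rho,u)\|_{H^k}^2$. Divide the momentum equation by $\rho$, apply $\partial^{k-1}$ and test with $L\partial^{k-1}u$. The commutator $[\partial^{k-1},\rho^{-1}]Lu$ is bounded in $L^2$ by $C(|\nabla\rho|_6|\nabla^ku|_3+|\nabla^{k-1}\rho^{-1}|_3|\nabla^2u|_6)$. Together with the Moser estimates for the other terms and for the transport equations, this gives $y_k'\le C(1+\|\nabla u\|_{W^{1,6}}^2)y_k$.
\end{proof}

\section{Collapse along material slices}

In this section we consider a strong solution of the above symmetric form on $[0,t_1]$, with $w|_{t=0}=w_0=\omega(x^\eps)$. We assume that
\begin{equation}\label{boot}
t_1\le T_1,\qquad \int_0^{t_1}E\dd t\le\eta,\qquad B\le\tfrac59Q+2K\quad\text{on }[0,t_1]\times\R^3 .
\end{equation}
The constants $T_1$ and $K$ will be fixed in Lemmas \ref{life} and \ref{cons}. Then $\eta$ is chosen small in terms of them, and $\eps$ is small. All other constants in this section depend only on $\omega$ and $\alpha$. In particular they do not depend on $K$, and until $T_1$ is fixed they do not depend on $T_1$.

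A \emph{slice} is a material curve in the $(r,z)$ half-plane which is a horizontal half-line at the final time $t_1$. Every particle lies on exactly one slice.

\subsection{Geometry of the slices and the life span}

\begin{lemma}\label{geom}
Along each trajectory $r(t)\le2r(0)$, so that $H=0$ for $r\ge2$. Moreover $r^{2/3}B\le C$. At each time, each slice is a graph over $r\ge0$ with slope $|\varsigma|\le1$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{traj}. Let $\phi=r^{2/3}B\exp(-C\int_0^tE)$, and let $\Phi$ be its supremum over $[0,t_1]\times\R^3$. The definition of $Q$ gives $\frac23Q\phi\le B\Phi$. So, for a suitable $C$,
\[
D_t\phi\le\phi\big(\tfrac23Q-B\big)\le B(\Phi-\phi).
\]
Hence $\Phi-\phi(t)\ge(\Phi-\sup\phi(0))e^{-t_1\sup B}$ everywhere. This forces $\Phi=\sup\phi(0)$.

The slope of a material curve obeys
\[
D_t\varsigma=G_{zr}+(G_{zz}-G_{rr})\varsigma-G_{rz}\varsigma^2 .
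\]
Here $G_{zr},G_{zz},G_{rz}=O(E)$, and $G_{rr}\le K+CE$ by \eqref{boot}. Solving backward from $\varsigma(t_1)=0$, we get $|\varsigma|\le C\eta e^{KT_1}\le1$.
\end{proof}

We label the particles of a slice by their initial radius $a$. Let $r(a,t)$ be the radius at time $t$. Then $r_a>0$ and $\partial_t\log r_a=G_{rr}+\varsigma G_{rz}$. Integrating along the slice, define
\[
\hQ(a,t)=\int_a^\infty B\,\frac{r_a}{r}\dd a,\qquad q(t)=\hQ(0,t).
\]

\begin{lemma}\label{compare}
For every axisymmetric field $v$ without swirl, $|Q-\hQ|\le C\|\nabla v-G^0\|_{C^\alpha}$. In particular $Q=\hQ+O(E)$, and
\begin{equation}\label{ric0}
q'=\frac12q^2-\frac12\int_0^\infty B^2\frac{\dd r}r+O(E)q ,
\end{equation}
where the integral is taken along the slice.
\end{lemma}

\begin{proof}
Let $E_v=\|\nabla v-G^0\|_{C^\alpha}$. By symmetry, on the axis $\nabla v-G^0$ is diagonal with equal horizontal entries. Therefore
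\begin{equation}\label{axis}
\Big|\partial_rv^r-\frac{v^r}r-\frac B2\Big|+|\partial_zv^r|\le CE_vr^\alpha .
\end{equation}
So the derivative of $v^r/r$ with respect to $r$ along the slice is $B/(2r)+O(E_vr^{\alpha-1})$. Integrate from $r$ to $2$ and use $v^r/r=-Q/2+O(E_v)$ at both ends. This gives the first claim. By \eqref{traj}, the logarithmic time derivative of $Br_a/r$ is $\hQ-B/2+O(E)$. Since $Br_a/r=-\partial_a\hQ$, we obtain \eqref{ric0}.
\end{proof}

\begin{lemma}[\textbf{Bound on the life span}]\label{life}
One can fix $T_1$ so that \eqref{boot} implies $t_1\le T_1-1$. Also $|Q(t_1)|_\infty\ge c>0$.
\end{lemma}

\begin{proof}
Choose $z_0$ with $\omega(0,z_0)\ne0$, and take the slice through the axis particle that starts at height $z_0/\eps$. Its initial flux $\int|b|r_a\dd a$ is at least $c>0$. Let the label $a_0$ divide this flux in half. Since $\partial_t(br_a)=O(E)br_a$, both halves stay bounded below. For the inner half, $|b|\le Cr^{-1/3}$ gives $r(a_0,t)\ge c$. For the outer half, the Cauchy--Schwarz inequality on $r\le2$ gives $\hQ(a_0,t)\ge c$, and then $r(a_0,t)\le2e^{-ct/2}$ by \eqref{traj}. Hence $t_1\le C$. At time $t_1$ we have $Q=\hQ$, which gives the second claim.
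\end{proof}

By \eqref{ric0} there is $c_1>0$ such that $q\le1$ on $[0,t_1]$ for every slice on which $|w_0|\le2c_1$. By (A1) and compactness there is $c_2>0$ such that
\begin{equation}\label{dich}
|\omega(0,z)|\le c_2\quad\Longrightarrow\quad\sup_r|\omega(r,z)|\le c_1 .
\end{equation}
Call a slice \emph{active} if $|w_0|>c_2$ at its axis particle. On any other slice $|w_0|\le c_1+C\eps\le2c_1$. So by \eqref{traj},
\begin{equation}\label{inactive}
q+B+J^{-1}\le C\quad\text{on inactive slices}.
\end{equation}

\subsection{The shape of an active slice}

\begin{lemma}[\textbf{Universal shape}]\label{shape}
There are $a_2,r_2>0$ with the following property. For each active slice and each $t\le t_1$ there are $0<\ell\le C$ and $h\simeq\ell^{\sqrt3-2}$ such that, along the slice,
\begin{equation}\label{sh}
b=\pm h\,\cB(r/\ell)\big(1+O(r^{\alpha/3})\big)\quad\text{for }0<r\le r_2 .
\end{equation}
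Moreover $J^{-1}\le C|w|\le Ca^{-2\sqrt3}$ for $a\le a_2$, and $J^{-1}\le C$ for $a\ge a_2$.
\end{lemma}

\begin{proof}
We may assume that $w_0>0$ at the axis particle. Fix $a_1>0$ so small that $w_0\ge c_2/2$ for $a\le a_1$.

\underline{Step 1}: An almost conserved quantity. Let $k(t)=\exp\int_0^tG_{zz}|_{a=0}\dd s\simeq1$. For $0<a\le a_1$ define
\[
m(a,t)=\int_0^akb\,r_a\dd a,\qquad \psi=\frac1{krb},\qquad p=2m\psi .
\]
Then $\psi m_a=r_a/r$ and $B\psi^2=(kr)^{-2}$. Also $p\to1$ as $a\to0$, because $w$ is continuous and nonzero on the axis. By \eqref{traj}, \eqref{axis} and $G_{zz}-G_{zz}|_{a=0}=O(Ea^\alpha)$,
\[
\partial_t\log m_a=O(Ea^\alpha),\qquad \partial_t\log\psi=\tfrac12B+O(Ea^\alpha).
\]
Thus $m(a,t)=m(a,0)(1+O(a^\alpha))\simeq a^2$, and $\psi(a,s)\le2\psi(a,t)$ for $s\le t$. From $|b|\le Cr^{-1/3}$ we get $m\le Cr^{2/3}$, that is,
\begin{equation}\label{rlow}
r(a,t)\ge ca^3\qquad(a\le a_1).
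\end{equation}
Now consider
\[
\mathcal C(a,t)=\psi^2-\frac43\int_a^{a_1}\psi^3m_a\dd a .
\]
Up to the error terms, $\partial_t\psi^2=k^{-2}r^{-2}$ and $\partial_t(\frac43\psi^3m_a)=2k^{-2}r^{-3}r_a$. These cancel except at the upper limit:
\[
\partial_t\mathcal C=\frac1{k^2r(a_1,t)^2}+O(Ea^\alpha)\psi^2+\int_a^{a_1}O(Ea^\alpha)\psi^3m_a\dd a .
\]
The first term is bounded by \eqref{rlow}. Since $w_0$ is Lipschitz, a direct computation gives $\mathcal C(a,0)=(1+O(a))/(6m(a,0)^2)$. Integrate in time, bounding past values of $\psi$ and $m_a$ by present ones, and multiply by $4m^2$. At the fixed time $t$ we obtain
\[
p^2\big(1+O(a^\alpha)\big)=\hat p^2+O(a^\alpha),\qquad
\hat p^2:=\frac23+\frac{16}3m^2\int_a^{a_1}(1+\epsilon)\psi^3m_a\dd a,
\]
where $\epsilon=\epsilon(a)$ is continuous and $|\epsilon|\le C\eta a^\alpha\le\frac12$. In particular $\hat p\ge\sqrt{2/3}$. Hence $p=\hat p(1+O(a^\alpha))$ for $a\le a_2$, if $a_2$ is small.

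\underline{Step 2}: The ODE for the shape. Use $s=\log m$ as the variable, for $s\le s_2:=\log m(a_2,t)$. Differentiating the definition of $\hat p^2$ gives
\begin{equation}\label{ode}
\frac{\dd\hat p}{\dd s}=f(\hat p)+O(e^{\alpha s/2})\hat p^2,\qquad \hat p(-\infty)=1 .
\end{equation}
The function $f$ is concave on $(0,\infty)$, with $f(1)=0$, $f(2)=\frac13$, $f'(2)=-\frac16$ and $f(3)<0$. For small $a_2$ it follows that $\hat p\le3$, and that $\hat p$ stays above $2$ once it has reached $2$. Let $s_*$ be the first point where $\hat p=2$; put $s_*=s_2$ if there is none. Define $y=y(s)$ by $\bar m(y)=e^s/m_*$, with $m_*$ chosen so that $\bar p(y(s_*))=2$. By \eqref{pr2}, the difference $d=\hat p-\bar p$ satisfies
\[
d'=\sigma(s)d+O(e^{\alpha s/2}),\qquad \sigma=\frac{f(\hat p)-f(\bar p)}{\hat p-\bar p},\qquad |d(s_*)|\le Ce^{\alpha s_*/2}.
\]
The last bound holds because either $d(s_*)=0$, or $s_*=s_2$ and $e^{s_2}\simeq1$.

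For $s_*<s\le s_2$ both $\hat p$ and $\bar p$ are at least $2$, so $\sigma\le0$. For $s<s_*$ both are below $2$, so concavity gives $\sigma\ge(f(2)-f(\bar p))/(2-\bar p)$. This lower bound is a fixed bounded function of $s-s_*$ which tends to $\frac13$ at $-\infty$. Hence $\int_s^{s'}\sigma\ge\frac14(s'-s)-C$ for $s\le s'\le s_*$. Solve the equation for $d$ forward and backward from $s_*$. Since $\alpha/2<1/4$, we find $|d|\le Ce^{\alpha s/2}$. Therefore
\[
p=\bar p(y)+O(m^{\alpha/2})\qquad(a\le a_2).
\]

\underline{Step 3}: Return to the radius. We have $\dd\log r/\dd s=p/2$ and $\dd\log y/\dd s=\bar p/2$. So there is $\ell>0$ with $r=\ell y\exp O(m^{\alpha/2})$, and
\[
b=\frac{2m}{kpr}=h\,\cB(y)\exp O(m^{\alpha/2}),\qquad h=\frac{m_*}{k\ell}.
\]
At $a=a_2$ we have $r\simeq1$, $m\simeq1$ and $y\ge y(s_*)$, which is an absolute constant. Since $\bar m\simeq\min(y^2,y^{\sqrt3-1})$, this gives $\ell\le C$ and $m_*\simeq\ell^{\sqrt3-1}$. Consequently $h\simeq\ell^{\sqrt3-2}$, and $m\le Cr^{\sqrt3-1}$ for $a\le a_2$. Now \eqref{sh} follows from $|y\cB'|\le C\cB$ and \eqref{rlow}.

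Finally, for $a\le a_2$,
\[
J^{-1}=\frac w{w_0}\le Cw\le\frac{Cm}{r^2}\le Cm^{-\sqrt3}\le Ca^{-2\sqrt3}.
\]
For $a\ge a_2$ we have $r\ge c$ at all times, so $Q\le C$ by Lemma \ref{geom}, and $J^{-1}\le C$ by \eqref{traj}.
\end{proof}

We measure the time remaining until blow-up by
\begin{equation}\label{tau}
\tau(t)=t_1-t+|Q(t_1)|_\infty^{-1}.
\end{equation}
By Lemma \ref{life}, $\tau\le C$.

\begin{lemma}[\textbf{Estimates for the magnetic field}]\label{cons}
One can fix $K$ so that \eqref{boot} implies
\begin{gather}
B\le\tfrac59Q+K,\qquad B\le Cr^{-1/\beta},\label{S1}\\
B\le\frac2\tau+C,\qquad Q\le\frac{12}{5\tau}+C(1+E),\qquad J^{-1}\le C\tau^{-12/5}\label{S2}
\end{gather}
on $[0,t_1]\times\R^3$. On every slice,
\begin{equation}\label{ric}
q'=\frac{q^2}{c_*}+O\big(1+q^{2-\alpha/2}+Eq\big).
\end{equation}
On an active slice, $q=c_*h^2(1+O(\ell^{\alpha/3}))$.
\end{lemma}

\begin{proof}
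By \eqref{inactive} we need only consider active slices. The bound $B\le Cr^{-1/\beta}$ follows from \eqref{sh}, $h\simeq\ell^{\sqrt3-2}$ and Lemma \ref{geom}. Since $1/\beta<5/9$, there is a small $r_3>0$ such that \eqref{sh} and \eqref{pr1} give, for $r\le r_3$,
\[
B\le\tfrac59\hQ+Ch^2\mathcal Q(r_3/\ell)\le\tfrac59\hQ+Cr_3^{-1/\beta}.
\]
For $r\ge r_3$, $B$ is bounded. Thus $B\le\frac59\hQ+K$ for a suitable $K\ge|B(0)|_\infty$. At time $t_1$ this is the first bound in \eqref{S1}. For an earlier time, use the slices that are horizontal at that time.

Integrating \eqref{sh} along the slice and using \eqref{pr1}, we get
\[
q=h^2\big(c_*+O(\ell^{\alpha/3})\big),\qquad \int_0^\infty B^2\frac{\dd r}r=h^4\big(c_*^2-2c_*+O(\ell^{\alpha/3})\big).
\]
When $q$ is large, $\ell\simeq q^{-\beta}$, and \eqref{ric} follows from \eqref{ric0}. When $q$ is bounded, so is $B$, and \eqref{ric} is immediate.

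Note that $1/c_*>0.42>5/12$. Suppose that $q(t)$ exceeds a large constant. Then, for small $\eta$, \eqref{ric} shows that $\tilde q(s)=q(s)\exp(C\int_t^sE)$ satisfies $\tilde q'\ge0.42\,\tilde q^2$ on $[t,t_1]$. Hence
\[
\frac1{q(t)}\ge0.42\,(t_1-t)+\frac1{\tilde q(t_1)}\ge\frac5{12}\tau(t).
\]
In all cases $q\le\frac{12}{5\tau}+C$. Now \eqref{S2} follows from $\hQ\le q$, Lemma \ref{compare} and \eqref{traj}.
\end{proof}

\section{A priori estimates away from vacuum}

Let $n$ be a large integer. We replace $\rho_0$ by $\varrho(x^\eps)+n^{-3}$, and define $u_0$ from this density as in \eqref{data}, so that $\dot u(0)=0$. Let $(H,\rho,u)$ be the smooth solution given by Lemma \ref{lsmooth}. By uniqueness it has the symmetry described in Section 2. In this section we assume \eqref{boot}, and also
\begin{equation}\label{stop}
|Q(t)|_\infty\le n\quad\text{on }[0,t_1].
\end{equation}
Our aim is to prove that $\int_0^{t_1}E\dd t\le C\eps^{1/4}$.

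The parameters are chosen in the following order: $\alpha$; then $T_1,K,\eta$; then a large integer $N$; then $\eps$; then $\delta$. Constants $C$ do not depend on $\eps,\delta_1,\delta_2,n,t_1$. Constants $C_\eps$ may depend on $\eps$.

\subsection{Lower order estimates}

On an active slice, the particles with $a\le a_2$ start in the slab $|\eps z|\le3$, where $\varrho\le Ca^4$. Since $2\sqrt3<4$, Lemma \ref{shape} and \eqref{inactive} show that the initial value of $\varrho(x^\eps)$ divided by $J$ is bounded on all trajectories. Also $n^{-3}J^{-1}\le C$, by \eqref{S2} and $\tau\ge1/n$. Together with Lemma \ref{cons}, this gives, for small $\delta$,
\begin{equation}\label{basic}
\begin{split}
&\rho\le C,\qquad P\le1,\qquad \dv u\le C(1+E),\qquad J\le C,\\
&|w|\le C\tau^{-12/5},\qquad B\le C\min\big(\tau^{-1},\,r^{-5/9}\big).
\end{split}
\end{equation}
Let $\Omega_t$ be the image of $\{r\le1,\ |\eps z|\le1\}$ under the flow. It contains the support of $H$ and has volume at most $C/\eps$.

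\begin{lemma}[\textbf{Estimate of the inertia}]\label{hoff}
Let $e(t)=\delta_1(|\rho\dot u|_2+|\rho\dot u|_6)$. If $\delta$ is small, then
\[
|u|_\infty+|\nabla u|_2+|\rho-\overline\rho|_2+\delta_1|\sqrt\rho\,\dot u|_2^2+\int_0^{t_1}|\nabla\dot u|_2^2\dd t\le C_\eps,
\]
\[
\int_0^{t_1}e^2\dd t\le\eps^2,\qquad |\nabla u^P|_{2N}\le\eps .
\]
\end{lemma}

\begin{proof}
Apply $D_t+\dv u$ to \eqref{mom}. By \eqref{piola} and $D_tG=\nabla\dot u-G^2$,
\[
\delta_1\rho D_t\dot u=\dv\big(\mathbb T(\nabla\dot u)+O((|G|+B+P)|G|)\big).
\]
Test this with $\dot u$. Add the $L^2$ estimates for $D_tG=\nabla\dot u-G^2$ and for the continuity equation. For $\mathcal D=1+\delta_1|\sqrt\rho\,\dot u|_2^2+|G|_2^2+|\rho-\overline\rho|_2^2$ we obtain
\[
\mathcal D'+\tfrac\mu2|\nabla\dot u|_2^2\le C\big(\mathcal D+|G|_4^4+|B|_4^4\big).
\]
By \eqref{basic}, $|B|_2\le C_\eps$ and $|B|_4^4\le C_\eps\tau^{-2/5}$. (Here we use that $\Omega_t$ has height at most $C/\eps$, since $\nabla u^z=O(E)$ and $r\le2$ on $\Omega_t$.) By \eqref{split} and Lemma \ref{lell},
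\[
|\nabla u^H|_4^4+|\nabla u^P|_4^4\le C(|B|_4^4+\mathcal D),\qquad
|\nabla u^I|_4^4\le|\nabla u^I|_2|\nabla u^I|_6^3\le C_\eps\delta_1^{3/2}\mathcal D^2 .
\]
In the last step we estimated $|\nabla u^I|_2$ from $u^I=u-u^H-u^P$. Since $\mathcal D(0)\le C_\eps$ and $\tau^{-2/5}$ is integrable, Gronwall's inequality and a continuity argument bound $\mathcal D$ and $\int|\nabla\dot u|_2^2$ by $C_\eps$ for small $\delta$. Then $\int e^2\le C_\eps\delta_1$ and $|\nabla u^P|_{2N}\le C_\eps\delta_2$.

The gradients of $u^P$ and $u^I$ are bounded in $L^2\cap L^6$, so these fields are bounded. Finally $|u^H(x)|\le C\int|x-x'|^{-2}B(x')\dd x'\le C$, because $B\le Cr^{-5/9}$ and $B=0$ for $r\ge2$.
\end{proof}

\begin{lemma}[\textbf{Polynomial bound on the gradients}]\label{crude}
There is $n_1\ge5$, depending only on $\mu$ and $\lambda$, such that
\[
\|\nabla(\rho,H)\|_{L^2\cap L^6}+[\nabla u^H]_{1/2}+[\nabla u^P]_{1/2}+[G^0]_{1/2}\le C\eps^{-1}\tau^{-n_1}.
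\]
\end{lemma}

\begin{proof}
Let $Z=\|\nabla(\rho,H)\|_{L^2\cap L^6}$, and let $C_0$ denote constants depending only on $\mu,\lambda$. By Lemma \ref{lell},
\begin{equation}\label{d2u}
\|\nabla^2u\|_{L^2\cap L^6}\le C_0|H|_\infty Z+C(Z+e).
\end{equation}
Differentiating the equations for $\rho$ and $H$, we therefore get
\[
Z'\le C_0(|G|_\infty+|B|_\infty)Z+C\tau^{-1/2}(Z+e).
\]
By \eqref{S2}, $|G|_\infty+|B|_\infty\le10/\tau+C(1+E)$. Hence $Z\le C\eps^{-1}\tau^{-10C_0-1}$. Morrey's inequality now bounds $[H]_{1/2}$, $[\nabla u^H]_{1/2}$ and $[\nabla u^P]_{1/2}$. For $G^0$, note that $Be_r\otimes e_r$ is quadratic in $H$, and that the definition of $Q$ gives $[Q]_{1/2}\le C|w|_\infty([H]_{1/2}+|w|_\infty)$.
\end{proof}

The exponent $n_1$ does not depend on $\alpha$. We may therefore take
\begin{equation}\label{alpha}
\alpha=\frac1{400n_1},\qquad N\ge600n_1 .
\end{equation}

\subsection{Regularity along a transported vector field}

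Let $\zeta\in C_c^\infty(\{|x|<3\})$ be radial, with $\zeta=1$ for $|x|\le2$. Define
\[
D_tY=GY,\qquad Y(0)=Y_0=\zeta(\eps x)e_z,\qquad M=\nabla Y .
\]
Then $Y$ commutes with $D_t$, has no swirl, and is supported in a set of volume at most $C\eps^{-3}$. We have
\begin{equation}\label{Meq}
\nabla(YF)=Y\nabla F+(\nabla F)M,\qquad D_tM=YG+GM-MG .
\end{equation}
On $\Omega_0$ we have $Y_0=e_z$. Since $G_{rr}\le K+CE$ and $G_{rz},G_{zr},G_{zz}=O(E)$, it follows for small $\eta$ that
\begin{equation}\label{cone}
|Y^r|\le1,\qquad \tfrac12\le Y^z\le2\qquad\text{on }\Omega_t .
\end{equation}
Put $\varphi=M_{\theta\theta}=Y^r/r$ and $g=M_{\theta\theta}-M_{rr}=-r\partial_r\varphi$. Then
\begin{equation}\label{phig}
\varphi(r,z)=\int_r^\infty g(s,z)\frac{\dd s}s .
\end{equation}

Call a function \emph{transported} if $D_t$ annihilates it. Let $\vartheta$ and $\pi_k$ be transported, with initial values $\dv Y_0$ and $\partial_z^k(w_0^2)$. Set $B_{(k)}=r^2J^{-2}\pi_k$, so that $B_{(0)}=B$. Taking the trace in \eqref{Meq} gives $Y\log J=\tr M-\vartheta$. By (A2), $Y_0\rho_0=0$, and $\vartheta=0$ on $\Omega_t$. Hence
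\begin{equation}\label{YB}
Y\rho=-\rho(\tr M-\vartheta),\qquad YB_{(k)}=B_{(k+1)}-2(M_{rr}+M_{zz})B_{(k)} .
\end{equation}
By Lemma \ref{shape} and \eqref{inactive}, $J^{-1}\le C(1+|w|)$. So for $k\le N$,
\begin{equation}\label{Bk}
|B_{(k)}|\le C\eps^k(1+B)\mathbf 1_{\Omega_t}.
\end{equation}

We introduce the axial frequency
\[
\Lambda(t)=\eps^{1/2}\tau^{-13/10}.
\]
Initially $|M|_{2N}\le C\eps^{1-3/(2N)}<\Lambda$. Let $t_2\le t_1$ be the largest time such that
\begin{equation}\label{bootM}
|M|_{2N}\le\Lambda\quad\text{on }[0,t_2].
\end{equation}
The next three lemmas concern this interval.

\begin{lemma}[\textbf{The flow is almost planar}]\label{slender}
We have
\begin{equation}\label{EH}
\|\nabla u^H-G^0\|_{C^\alpha}+\|\nabla u^P\|_{C^\alpha}\le C\eps^{1/4}\tau^{-0.74}.
\end{equation}
Consequently $E\le C(\eps^{1/4}\tau^{-0.74}+e)$ and $\int_0^{t_2}\tau^{1/2}E^2\dd t\le C\eps^{1/2}$.
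\end{lemma}

\begin{proof}
Let $\chi=\zeta(\Lambda re_r)$, $B_1=\chi B$ and $B_2=B-B_1$. For $i=1,2$, define $Q_i$ and $G_i^0$ from $B_i$ as before, and let $u_i$ solve
\[
Lu_i=\dv\big(B_i(e_\theta\otimes e_\theta-\tfrac12I)\big)=\nabla_hQ_i-\tfrac12\nabla B_i,
\]
where $\nabla_h$ is the horizontal gradient. Then $u^H=u_1+u_2$. By Lemma \ref{lell} and \eqref{basic},
\[
|\nabla u_2|_{2N}+|G^0_2|_{2N}\le C|B_2|_{2N}\le C\eps^{-1/(2N)}\Lambda^{5/9}.
\]

Let $v=-\frac12Q_1re_r$. Then $\nabla v=G_1^0+\partial_zv\otimes e_z$, $\dv v=\frac12B_1-Q_1$ and $\triangle_hv=\nabla_h\dv v$. Since $2\mu+\lambda=1$,
\[
L(u_1-v)=\mu\,\partial_z(\partial_zv)+e_z\dv\Big((1-\mu)\partial_zv-\frac{e_r}{2r}\int_0^r\partial_zB_1\,s\dd s\Big).
\]
Therefore
\begin{equation}\label{u1}
|\nabla u_1-G^0_1|_{2N}\le C\Big|r\int_r^\infty\partial_zB_1\frac{\dd s}s\Big|_{2N}+C\Big|\frac1r\int_0^r\partial_zB_1\,s\dd s\Big|_{2N}.
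\end{equation}
On $\Omega_t$ we have $\partial_z=(Y-\varphi r\partial_r)/Y^z$. So $\partial_zB_1=F_0+r\partial_rF_1$, where
\[
F_1=-\frac{\chi\varphi B}{Y^z},\qquad F_0=\frac{\chi\,YB}{Y^z}+Br\partial_r\Big(\frac{\chi\varphi}{Y^z}\Big).
\]
These functions vanish for $r\ge3/\Lambda$ and outside $\Omega_t$. By \eqref{cone}, \eqref{YB}, \eqref{Bk} and $rB\le Cr^{4/9}$,
\[
r|F_0|+r|F_1|\le C\Lambda^{-4/9}(|M|+\eps\mathbf 1_{\Omega_t}).
\]
Integrate the $F_1$ terms in \eqref{u1} by parts and apply \eqref{hardy}. The right-hand side of \eqref{u1} is then at most $C(|rF_0|_{2N}+|rF_1|_{2N})\le C\Lambda^{5/9}$. With Lemma \ref{hoff}, we have shown that
\[
|\nabla u^H-G^0|_{2N}+|\nabla u^P|_{2N}\le C\eps^{5/18-1/(2N)}\tau^{-13/18}.
\]
Interpolate this with Lemma \ref{crude} by means of \eqref{holder}. By \eqref{alpha} the exponent there is at most $1/(100n_1)$, and \eqref{EH} follows. Finally $\|\nabla u^I\|_{C^\alpha}\le C\|\nabla u^I\|_{W^{1,6}}\le Ce$.
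\end{proof}

Define
\[
\Gamma=\tau^{-1}+E,\qquad X=\Gamma+\Lambda^{-N}\big(|Y^NG|_2+\Gamma|Y^{N-1}M|_2\big).
\]
By \eqref{S2}, $|G|_\infty+|B|_\infty+|P|_\infty\le C_1\Gamma$. Here and below $C_1$ denotes constants that are also \emph{independent of $N$}. In the next lemma the top order terms grow at a rate $C_1/\tau$, while the weight $\Lambda^{-N}$ provides a damping proportional to $N/\tau$.

\begin{lemma}[\textbf{Higher order estimate}]\label{high}
If $N$ is large enough, then $\int_0^{t_2}\tau^2X^2\dd t\le C$.
\end{lemma}

\begin{proof}
\underline{Step 1}: Products. A \emph{term of weight $k$} is a product of frame components of
\[
S_j,\ M_{k_1},\dots,M_{k_i},\qquad i\ge0,\quad k_1,\dots,k_i\ge1,\quad j+k_1+\dots+k_i=k .
\]
Here $S_j$ is $Y^jG$ or $B_{(j)}$, or $P$ if $j=0$; and $M_k$ is $Y^{k-1}M$ or $Y^{k-1}\vartheta$. By \eqref{YB}, $Y$ maps a term of weight $k$ to a linear combination of terms of weight $k+1$. By Lemma \ref{lint} and \eqref{bootM},
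\[
|Y^jG|_{2N/j}\le C\Lambda^j\Gamma(X/\Gamma)^{j/N},\qquad |Y^{k-1}M|_{2N/k}\le C\Lambda^k(X/\Gamma)^{(k-1)/(N-1)}.
\]
By \eqref{Bk} and the bounds on the volumes of the supports, $|B_{(j)}|_{2N/j}\le C\Lambda^j\Gamma$ and $|Y^{k-1}\vartheta|_{2N/k}\le C\Lambda^k$. We call $Y^NG$ and $S_0Y^{N-1}M$ the \emph{principal} terms. For any other term of weight $k\le N$, the exponents of $X/\Gamma$ add up to less than $1$. By H\"older's inequality there is thus $s=s(N)<1$ such that
\begin{equation}\label{lower}
|\text{non-principal term of weight }k|_{2N/k}\le C\Lambda^k\mathcal R,\qquad \mathcal R:=\Gamma(X/\Gamma)^s .
\end{equation}

Let $U=Y^Nu$. Define $\Sigma_0=\Sigma$ and $\Sigma_{k+1}=Y\Sigma_k+\Sigma_k\tr M-\Sigma_kM^\top$, so that $\Sigma_k$ consists of terms of weight $k$. In $\nabla U$ and $\Sigma_N$, a factor $Y^{N-1}M$ arises only if the first differentiation produces $M$ and all later ones fall on that factor. Its coefficient is therefore independent of $N$. Using \eqref{Meq}, we conclude that each of
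\begin{equation}\label{three}
\nabla U-Y^NG,\qquad \Sigma_N-\mathbb T(\nabla U),\qquad D_tY^{N-1}M-\nabla U
\end{equation}
has $L^2$ norm at most $C_1\Gamma|Y^{N-1}M|_2+C\Lambda^N\mathcal R$.

\underline{Step 2}: The equation for $U$. Apply $(Y+\tr M-\vartheta)^N$ to \eqref{mom}. By \eqref{YB} and \eqref{piola},
\begin{equation}\label{Ueq}
\delta_1\rho D_tU=\dv\Sigma_N+\sum_{k=1}^N\Theta_k\dv\Sigma_{N-k}.
\end{equation}
Each $\Theta_k$ is a polynomial in $\vartheta,Y\vartheta,\dots$, and so it is transported. Its initial value is $\eps^k\Theta_k^0(\eps x)$ for a fixed $\Theta_k^0\in C_c^\infty$. We have $D_t\nabla\Theta_k=-G^\top\nabla\Theta_k$ and $-G^0\le\frac12QI$. Hence \eqref{S2} gives $|\nabla\Theta_k|\le C\eps^{k+1}\tau^{-6/5}$, and
\[
|\Theta_k|_{2N/k}+\eps^{-1}|\nabla\Theta_k|_{2N/k}\le C\Lambda^k .
\]
The support of $U$ has volume at most $C\eps^{-3}$, so $|U|_2\le C\eps^{-1}|\nabla U|_2$ by Sobolev's inequality. By \eqref{lower}, for $k\ge1$,
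\[
\Big|\int\Sigma_{N-k}:\nabla(\Theta_kU)\Big|\le C\Lambda^N\mathcal R\,|\nabla U|_2 .
\]

\underline{Step 3}: The energy estimate. Put
\[
\mathcal F=\Lambda^{-2N}\big(\tau\delta_1|\sqrt\rho\,U|_2^2+|Y^{N-1}M|_2^2\big),\qquad V=\Lambda^{-N}|\nabla U|_2 .
\]
Test \eqref{Ueq} with $\tau U$, and the last expression in \eqref{three} with $Y^{N-1}M$. Since $\tau\Gamma^2\ge\Gamma\ge1/\tau$, Young's inequality gives
\[
\mathcal F'+\frac{13N}{5\tau}\mathcal F+\frac\mu2\tau V^2\le C_1\tau\Gamma^2\mathcal F+C\tau\mathcal R^2 .
\]
Since $s<1$, the bound on the first expression in \eqref{three} implies
\begin{equation}\label{XV}
X\le C\big(V+\Gamma\mathcal F^{1/2}+\Gamma\big).
\end{equation}
For the same reason, $C\mathcal R^2\le\frac\mu4V^2+\Gamma^2\mathcal F+C\Gamma^2$. We now fix $N\ge C_1+2$ satisfying \eqref{alpha}. As $\tau\Gamma^2\le2/\tau+2\tau E^2$, we obtain
\begin{equation}\label{Fineq}
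\mathcal F'+\frac{\mathcal F}\tau+\frac\mu4\tau V^2\le\frac C\tau+C\tau E^2(\mathcal F+1).
\end{equation}

In the slab $|\eps z|<3$ we have $L\partial_zu_0=\partial_z(\rot H_0\times H_0)$. Interior regularity gives $|U(0)|_2\le C_\eps$, uniformly in $n$. Also $|Y_0^{N-1}\nabla Y_0|_2\le C\eps^{N-3/2}$. So $\mathcal F(0)\le C$ if $\delta$ is small. Since $\int\tau E^2\le C$ by Lemma \ref{slender}, \eqref{Fineq} gives $\mathcal F\le C$. Multiplying \eqref{Fineq} by $\tau$ and integrating then gives $\int\tau^2V^2\le C$. The lemma follows from \eqref{XV}.
\end{proof}

\begin{lemma}[\textbf{Improved first order estimate}]\label{first}
We have $|M|_{2N}\le C\eps^{7/10}\tau^{-19/15}$.
\end{lemma}

\begin{proof}
Write $\|\cdot\|=|\cdot|_{2N}$ and $\eps_1=\eps^{7/10}$. Note that $\|M(0)\|\le C\eps_1$.

\underline{Step 1}: The error terms. Let $\phi$ be one of $G_{zz}$, $G_{rz}$, $G_{zr}$ and $G_{rr}-G_{\theta\theta}-\frac12B$. Then $|\phi|_\infty\le CE$, and $|Y^N\phi|_2\le C\Lambda^NX$ by \eqref{lower}. By Lemma \ref{lint},
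\[
\|Y\phi\|+E\|M\|\le CF,\qquad F:=\Lambda E^{1-1/N}X^{1/N}.
\]
H\"older's inequality and Lemmas \ref{slender} and \ref{high} give
\begin{equation}\label{Fint}
\int_0^{t_2}\tau^{11/10}F\dd t\le C\eps^{1/2}\Big(\int\tau^{-0.22}E\dd t\Big)^{1-\frac1N}\Big(\int\tau X\dd t\Big)^{\frac1N}\le C\eps_1 .
\end{equation}
By \eqref{Meq}, up to errors of norm at most $CF$,
\[
D_tM_{zz}=0,\qquad D_tM_{rz}=\tfrac12(B-Q)M_{rz},\qquad D_tM_{zr}=\tfrac12(Q-B)M_{zr}.
\]
We use $\dv u\le C(1+E)$, \eqref{S1}, \eqref{S2} and \eqref{Fint} in Gronwall's inequality. This gives
\begin{equation}\label{offdiag}
\|M_{zz}\|+\|M_{rz}\|\le C\eps_1\tau^{-11/10},\qquad \|M_{zr}\|\le C\eps_1\tau^{-6/5}.
\end{equation}
In the same way $D_tg=-\frac12YB$ up to such errors. By \eqref{YB}, \eqref{Bk} and \eqref{offdiag},
\begin{equation}\label{geq}
D_tg=B(\varphi-g)+\mathcal S,\qquad \|\mathcal S\|\le C\big(F+\eps_1\tau^{-21/10}\big).
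\end{equation}

\underline{Step 2}: A weighted estimate. Let $R=\tau^{7/4}$, $W=\min(r,R)^{2/3}$ and $\tilde g=W|g|$. Then $D_tW\le(-\frac13Q\mathbf 1_{r<R}+CE)W$. Split the integral \eqref{phig} at $s=R$. Since $BW\le CR^{-5/9}R^{2/3}$, we get
\[
D_t\tilde g\le\mathbf 1_{r<R}\,\mathcal I+CE\tilde g+CR^{-5/9}\int_r^\infty\tilde g\frac{\dd s}s+W|\mathcal S|,
\]
where
\[
\mathcal I=-\Big(\frac Q3+B\Big)\tilde g+B\int_r^R\Big(\frac rs\Big)^{2/3}\tilde g(s)\frac{\dd s}s .
\]
The first inequality in \eqref{S1} says that $r^{5/9}(Q+\frac95K)$ is nondecreasing in $r$. Hence $B(r)(r/s)^{2/3}\le Q(s)+2K$ for $r\le s$. We combine this with
\[
\tilde g(r)^{2N-1}\tilde g(s)\le\tilde g(r)^{2N}+\frac{\tilde g(s)^{2N}}{2N},\qquad \int_r^R\Big(\frac rs\Big)^{2/3}\frac{\dd s}s\le\frac32,
\]
and with Fubini's theorem. The result is
\[
\int_{r<R}\mathcal I\,\tilde g^{2N-1}\dd x\le\int_{r<R}\Big(\frac B2-\frac Q3+\frac{Q+2K}{2N}\Big)\tilde g^{2N}\dd x\le C\|\tilde g\|^{2N},
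\]
because $\frac B2-\frac Q3\le-\frac Q{18}+\frac K2$. By \eqref{hardy},
\[
\frac{\dd}{\dd t}\|\tilde g\|\le C\big(1+E+\tau^{-35/36}\big)\|\tilde g\|+\tau^{7/6}\|\mathcal S\| .
\]
Since $\frac76>\frac{11}{10}$, \eqref{Fint} and \eqref{geq} give $\|\tilde g\|\le C\eps_1$.

\underline{Step 3}: Removal of the weight. As $W$ is nondecreasing in $r$, \eqref{hardy} gives $\|W\varphi\|\le C\eps_1$. By \eqref{basic},
\[
Br^{-2/3}=B^{2/3}|w|^{2/3}\le C\tau^{-34/15},\qquad BR^{-2/3}\le C\tau^{-13/6}.
\]
So $\|B\varphi\|\le C\eps_1\tau^{-34/15}$. Returning to \eqref{geq} and dropping the damping term $-Bg$, we obtain $\|g\|\le C\eps_1\tau^{-19/15}$. By \eqref{phig} and \eqref{hardy}, $\|\varphi\|$ obeys the same bound. Together with \eqref{offdiag}, this controls all entries of $M$.
\end{proof}

Since $\frac{19}{15}<\frac{13}{10}$, Lemma \ref{first} gives $|M|_{2N}\le\Lambda/2$ for small $\eps$. Hence $t_2=t_1$. Lemma \ref{slender} therefore holds on all of $[0,t_1]$, and for small $\eps$,
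\begin{equation}\label{closed}
\int_0^{t_1}E\dd t\le C\eps^{1/4}\le\frac\eta2 .
\end{equation}

\section{Proof of Theorem \ref{main}}

\underline{Step 1}: The approximate solutions. For the $n$-th solution of Section 4, let $t_n>0$ be the supremum of the times $t_1$ in its interval of existence for which \eqref{boot} and \eqref{stop} hold. For all such $t_1$ we have $\tau\ge1/n$ and $\rho\ge cn^{-3}$. By Lemmas \ref{hoff} and \ref{crude}, \eqref{d2u} and Lemma \ref{lsmooth}, the solution extends beyond $t_n$. The three conditions in \eqref{boot} are strictly improved by Lemma \ref{life}, \eqref{closed} and \eqref{S1}. Therefore $|Q(t_n)|_\infty=n$, and all our estimates hold on $[0,t_n]$ with
\[
\tau=\tau_n=t_n-t+\frac1n .
\]

On any slice, \eqref{ric0} gives $q'\le\frac12q^2+CEq$, and so
\begin{equation}\label{qlow}
\frac1{q(t)}\le C\Big(t_1-t+\frac1{q(t_1)}\Big).
\end{equation}
Apply this with $t_1=t_n$ to a slice with $q(t_n)=n$. This slice is active. Let $z_n(t)$ be the height of its axis particle; then $|z_n(0)|\le1/\eps$. Since $q(0)\le C$, we get $t_n\ge c>0$. Lemma \ref{compare} with $v=u^H$, together with \eqref{EH}, gives on all slices
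\begin{equation}\label{QQ}
|Q-\hQ|\le C\tau^{-3/4}.
\end{equation}
Hence
\begin{equation}\label{Qlow}
Q(t,0,z_n(t))\ge c\,\tau_n^{-1}-C\tau_n^{-3/4}.
\end{equation}

\underline{Step 2}: The limit. Along a subsequence $t_n\to T\in(0,T_1]$, and $z_n(0)$ converges. On each $[0,T']$ with $T'<T$, Lemmas \ref{hoff} and \ref{crude} and \eqref{d2u} bound all the norms in \eqref{strong} uniformly in $n$. By the Aubin--Lions lemma, a further subsequence converges locally uniformly on $[0,T)\times\R^3$ to a solution with data \eqref{data} and with these bounds. Time continuity follows from the equations in the usual way \cite{CCK}. So the limit is the strong solution.

From now on $\tau=T-t$. The functions $Q$ converge locally uniformly as well, since $w$ is uniformly bounded on $[0,T']$. The bounds \eqref{S1}, \eqref{EH}, the bounds on $\rho$ and $B$ in \eqref{basic}, and those of Lemma \ref{hoff} pass to the limit. For the inertial term we use weak convergence in $L^2_t(L^2\cap L^6)$. Also $Q\le C/\tau$, by \eqref{QQ} and the bound on $q$ in the proof of Lemma \ref{cons}. This proves (i) and the upper bounds in (ii). Moreover
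\[
E\le C\big(\eps^{1/4}\tau^{-0.74}+e\big),\qquad \int_t^TE\dd s\le C\eps^{1/4}\tau^{1/4}.
\]
Thus the limit satisfies \eqref{boot} for every $t_1<T$, and Section 3 and \eqref{QQ} apply to it.

On the axis, $\rot H=2we_z$ and
\begin{equation}\label{waxis}
D_tw=(Q+O(E))w .
\end{equation}
The trajectories $z_n$ converge to a trajectory on which $w_0\ne0$ and \eqref{Qlow} holds with $\tau$ in place of $\tau_n$. By \eqref{waxis}, $\rot H$ is unbounded along it.

\underline{Step 3}: Asymptotics. Let $z(t)$ be any axis trajectory along which $\rot H$ is unbounded, and write $Q_0(t)=Q(t,0,z(t))$. By \eqref{waxis} there are times $s_k\to T$ with $Q_0(s_k)\to\infty$. Let $q_k$ be the function $q$ of the slice through this particle which is horizontal at time $s_k$. Fix $t$ close to $T$. By \eqref{qlow}, $1/q_k\le C(T-t)$ on $[t,s_k]$ for large $k$. By \eqref{ric},
\[
\Big(\frac1{q_k}\Big)'=-\frac1{c_*}+O\Big(q_k^{-\alpha/2}+\frac E{q_k}\Big).
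\]
Integrate over $[t,s_k]$, let $k\to\infty$ and use \eqref{QQ}. This gives
\[
Q_0(t)=\frac{c_*}\tau\big(1+O(\tau^{\alpha/2})\big).
\]
Then \eqref{waxis} shows that, for some $w_*\neq0$,
\[
w(t,0,z(t))=w_*\tau^{-c_*}\big(1+O(\tau^{\alpha/2})\big).
\]

Now apply Lemma \ref{shape} with $t_1=t$ to the horizontal slice $z=z(t)$. This slice is active and has $q=Q_0(t)$. By Lemma \ref{cons},
\[
h=\tau^{-1/2}\big(1+O(\tau^{\alpha/2})\big).
\]
Letting $r\to0$ in \eqref{sh} gives $|w(t,0,z(t))|=h\cB'(0)/\ell$. Since $c_*-\frac12=\beta$, it follows that
\[
\ell=\ell_0\tau^{\beta}\big(1+O(\tau^{\alpha/2})\big),\qquad \ell_0=\cB'(0)/|w_*| .
\]
Insert these expressions into \eqref{sh} and use $|y\cB'|\le C\cB$. After returning to the original units, we obtain \eqref{asym} with $\kappa=\alpha/3$. Evaluating \eqref{asym} at $r=\ell_0(T-t)^\beta$ gives the lower bound in (ii). In particular the strong solution cannot be continued beyond $T$. This completes the proof of Theorem \ref{main}. \qed

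\end{document}
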